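\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\rM}{\mathrm{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Ve}{\boldsymbol{e}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\minRes}{minRes}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
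\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}[mainth]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[A projective compactification on which iteration is regular]
{A projective compactification of the moduli of rational functions on which
all iterate maps are regular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{dynamical moduli, iterate maps, projective compactification,
homogeneous filled Julia set, inverse reduction, moduli height}


\begin{abstract}
For every integer $d\ge 2$, we construct a normal projective compactification
$\rM_d^*$ of the moduli space $\rM_d$ of rational functions of degree $d$, over
$\bZ$ and over any field, such that every iterate map extends to a finite
morphism $\rM_d^*\to\rM_{d^n}^*$. On the GIT compactifications, by contrast, no
iterate map is regular. The construction rests on a finiteness theorem in
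non-archimedean dynamics: the lattice spanned by the homogeneous filled Julia
set has a basis given by two fixed points, by a $2$-cycle, or by a fixed point
and one of its preimages. We classify the irreducible components of the boundary
of $\rM_d^*$ by partitions, and identify $\rM_2^*$ with the weighted projective
plane $\bP(1,1,2)$. We also show that the minimum of the complex
Arakelov--Green function gives a continuous Green function for the boundary
divisor. This yields an ample Weil height on $\rM_d$ that is exactly invariant
under iteration.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{A growth filtration on dynamical moduli}\label{sec:form}

Let $B$ be $\bZ$ or a field, let $d\ge 2$, and set $w:=d(d-1)$. Let $V_d^\circ$
be the affine $B$-scheme of pairs $F=(F_0,F_1)$ of binary forms of degree $d$
whose resultant $\Res F$ is invertible. We regard $F$ as a self-map of the plane
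and call it a lift of $\phi(z)=F_1(1,z)/F_0(1,z)\in\Rat_d$. The group $\GL_2$
acts on $V_d^\circ$ by $F^M:=M^{-1}\circ F\circ M$, and the dynamical moduli
space of Silverman \cite{Silverman98} is
\begin{gather*}
 \rM_{d,B}=\Spec A_d,\qquad A_d:=B[V_d^\circ]^{\GL_2}.
\end{gather*}
Its geometric points are the conjugacy classes of rational functions of degree
$d$. The map $F\mapsto F^n$ induces the $n$th iterate morphism
$\Phi_n:\rM_{d,B}\to\rM_{d^n,B}$.

In this paper, a \emph{non-archimedean field} $K$ is always algebraically
closed, complete, and non-trivially valued, with no restriction on the
characteristic or the residue characteristic. We write $K^\circ$ for its
valuation ring, $\tilde K$ for its residue field, and $a\mapsto\tilde a$ for
reduction. We say that $K$ is \emph{over $B$} if it is equipped with a
homomorphism $B\to K^\circ$.

Let $K$ be $\bC$ or a non-archimedean field, and let $F$ be a lift of
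$\phi\in\Rat_d(K)$. The homogeneous filled Julia set $\cK_F$ is the set of points
of $K^2$ with bounded forward orbit under $F$. Writing $X\wedge Y:=\det(X,Y)$, we
set
\begin{gather}
 \Theta(\phi):=\log\sup_{X,Y\in\cK_F}|X\wedge Y|+\frac{1}{w}\log|\Res F|.
 \label{eq:Theta}
\end{gather}
This number depends only on the conjugacy class of $\phi$, and
\begin{gather}
 \Theta(\phi^n)=\Theta(\phi)\quad\text{for every }n\ge 1\label{eq:inv}
\end{gather}
(see Subsection \ref{sec:res}). It equals $-\inf g_\phi$, where $g_\phi$ is the
normalized Arakelov--Green function of $\phi$ on $\bP^1(K)\times\bP^1(K)$
\cite[\S10.2]{BR10}. The supremum in \eqref{eq:Theta} is the wedge diameter of
$\cK_F$, which Baker \cite{Baker09} used in studying potential good reduction.

We filter $A_d$ by growth with respect to $\Theta$. For $m\ge 0$, let $R_{d,m}$
be the set of all $a\in A_d$ such that $|a(\phi)|\le e^{m\Theta(\phi)}$ for every
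non-archimedean field $K$ over $B$ and every $\phi\in\Rat_d(K)$. Set
\begin{gather*}
 R_d:=\bigoplus_{m\ge 0}R_{d,m}T^m\subset A_d[T]
 \quad\text{and}\quad
 \rM^*_{d,B}:=\Proj R_d .
\end{gather*}

\subsection{Regularity of iterate maps}\label{sec:mainresults}

The problem of compactifying $\rM_d$ compatibly with iteration goes back to
DeMarco \cite{DeMarcoJAMS}. She showed over $\bC$ that, for all $d,n\ge 2$, the
map $\overline{\rM}_d\dashrightarrow\overline{\rM}_{d^n}$ between Silverman's GIT
compactifications is not regular, and that no finite sequence of blow-ups of
$\overline{\rM}_2$ resolves all of these maps for $d=2$
\cite[Theorems 10.1 and 1.3]{DeMarcoJAMS}. Kiwi and Nie \cite{KN23} determined
the indeterminacy loci over $\bC$, and Okuyama \cite{Okuyama26} did so in every
characteristic and studied their dimensions. Iteration does extend to the inverse
limit of the successive resolutions \cite{DeMarcoJAMS,KN25,OkuyamaQuadratic}, but
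already for $d=2$ this limit is not a variety. On the stable map compactification
of Schmitt \cite{Schmitt} and on the Chow quotient of Gotou \cite{Gotou},
iteration is obtained as a rational map. Positive results are known on the loci
of polynomials \cite{DeMarcoPoly} and of Newton maps \cite{Nie}.

Our principal result gives a projective solution on the whole moduli space, in
every degree.

\begin{mainth}\label{th:main}
Let $B$ be $\bZ$ or a field, and let $d\ge 2$.
\begin{enumerate}[(i)]
\item\label{item:fg} The $B$-algebra $R_d$ is finitely generated. The scheme
$\rM^*_{d,B}$ is integral, normal, and projective over $B$. It contains
$\rM_{d,B}$ as the complement of the ample effective $\bQ$-Cartier divisor
$\partial_d:=\operatorname{div}(T)$.
\item\label{item:iterate} For every $n\ge 2$, the iterate map extends to a finite
morphism
\begin{gather*}
 \Phi_n:\rM^*_{d,B}\to\rM^*_{d^n,B},\quad\text{and}\quad
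 \Phi_n^*\partial_{d^n}=\partial_d .
\end{gather*}
\item\label{item:quad} We have
$\rM^*_{2,\bZ}=\Proj\bZ[T,\sigma_1T,\sigma_2T^2]=\bP(1,1,2)$, where
$\sigma_1,\sigma_2$ are the first two elementary symmetric functions of the fixed
point multipliers.
\end{enumerate}
\end{mainth}

This is consistent with DeMarco's theorems, because the targets have been changed
as well as the sources.

Since $\Theta$ is defined by an infinite process, the main point is finite
generation. It comes from the following local theorem. A \emph{lattice} is the
$K^\circ$-span of a basis of $K^2$. An \emph{invariant pair} of $F$ is a basis
$(X_0,X_1)$ of $K^2$ such that $F(\{X_0,X_1\})\subset\{X_0,X_1\}$. Thus it lies
over two fixed points of $\phi$, over a $2$-cycle, or over a fixed point and
another preimage of that point. We write $\|F\|$ for the maximum of the absolute
values of the coefficients of $F$, and $\minRes(\phi)\ge 0$ for the infimum of
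$\log(\|F\|^{2d}/|\Res F|)$ over all lifts of all conjugates of $\phi$.

\begin{mainth}\label{th:lattice}
Let $K$ be a non-archimedean field, and let $F$ be a lift of
$\phi\in\Rat_d(K)$, $d\ge 2$.
\begin{enumerate}[(i)]
\item\label{item:hull} The $K^\circ$-module $\Lambda_F$ spanned by $\cK_F$ has a
basis that is an invariant pair of $F$. It is the smallest lattice $\Lambda$
such that $F^{-1}(\Lambda)\subset\Lambda$.
\item\label{item:max} We have
\begin{gather*}
 e^{w\Theta(\phi)}=\max\bigl\{|(X_0\wedge X_1)^w\Res F|:
 (X_0,X_1)\text{ is an invariant pair of }F\bigr\},
\end{gather*}
and an invariant pair attains the maximum if and only if it is a basis of
$\Lambda_F$.
\item\label{item:minres} We have
$\minRes(\phi)\le w\Theta(\phi)\le(2d-1)\minRes(\phi)$. Moreover, $\phi$ has
potential good reduction if and only if $\Theta(\phi)=0$.
\end{enumerate}
\end{mainth}

The lattice $\Lambda_F$ determines a type II point of the Berkovich projective
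line, and this point is the same for all iterates of $\phi$. It takes the place
of Rumely's minimal resultant locus \cite{Rumely15}, whose motion under iteration
is a source of the GIT indeterminacy \cite{Okuyama26}. Theorem \ref{th:lattice}
may be compared with Serre's lemma that the generators of a group and their
pairwise products decide whether it fixes a point of a tree
\cite[I.6.5]{Serre}, and with Benedetto's criterion for potential good reduction
in terms of fixed points and their preimages \cite{Benedetto14}.

\subsection{The boundary and the height}\label{sec:boundaryintro}

On the boundary of $\rM_d^*$, it is $F^{-1}$ rather than $F$ that has a limit.
We call $F$ \emph{normalized} if $\Lambda_F=(K^\circ)^2$. This can always be
arranged by a conjugation, which is unique up to $\GL_2(K^\circ)$. By Theorem
\ref{th:lattice}, $F^{-1}$ then preserves $(K^\circ)^2$. It reduces to a
$d^2$-valued self-map $\Gamma_F$ of $\tilde K^2$, which we call the
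\emph{inverse reduction} of $F$ (see Section \ref{sec:inverse}). Every iterate
$F^n$ is again normalized, and $\Gamma_{F^n}=(\Gamma_F)^n$.

Let $k$ be an algebraically closed field. For $K$ over $k$ and
$\phi\in\Rat_d(K)$, let $\spe(\phi)\in\rM^*_{d,k}(\tilde K)$ be the
specialization of the class of $\phi$. A \emph{boundary type} of degree $d$ is a
multiset $\Ve=\{e_1,\ldots,e_r\}$ of positive integers such that
\begin{gather*}
 r\ge 2\quad\text{and}\quad 0\le e_0:=d-(e_1+\cdots+e_r)\le\frac{r-1}{2}.
\end{gather*}
To such an $\Ve$ we attach the rational function
\begin{gather}
 \phi_{\Ve}(z):=\frac{Q_0}{P_0}(z)
 +\sum_{j=1}^r\frac{Q_j}{P_j}\Bigl(\frac{z-a_j}{t^{1/e_j}}\Bigr).\label{eq:family}
\end{gather}
Here each $P_j$ is monic of degree $e_j$, $\deg Q_0\le e_0$, and for $j\ge 1$ we
require $P_j(0)=0$ and $\deg Q_j<e_j$. The $a_j$ and the free coefficients of the
$P_j,Q_j$ make $2d+1$ parameters. We take them to be independent transcendentals
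over $k$, and regard $\phi_{\Ve}$ as defined over the completed algebraic closure
of $k(\text{parameters})((t))$.

\begin{mainth}\label{th:boundary}
Let $k$ be an algebraically closed field, and let $d\ge 2$.
\begin{enumerate}[(i)]
\item\label{item:points} Let $K$ be a non-archimedean field over $k$ with
$\tilde K=k$. As $\phi\in\Rat_d(K)$ ranges over the functions without potential
good reduction, the boundary point $\spe(\phi)$ and the $\GL_2(k)$-conjugacy
class of the inverse reduction determine each other up to finitely many
possibilities.
\item\label{item:components} The map $\Ve\mapsto\spe(\phi_{\Ve})$ is a bijection
from the boundary types of degree $d$ onto the generic points of the irreducible
components of $\rM^*_{d,k}\setminus\rM_{d,k}$.
\end{enumerate}
\end{mainth}

For example, the boundary has $1$, $2$, and $5$ components when $d=2$, $3$, and
$4$, respectively.

Although $R_d$ was defined using only non-archimedean fields, the archimedean
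$\Theta$ fits the same compactification.

\begin{mainth}\label{th:complex}
The function $\Theta$ is continuous and plurisubharmonic on $\rM_d(\bC)$, and is
a continuous Green function for $\partial_d$ on $\rM^*_{d,\bC}(\bC)$. That is, if
$\varphi$ is a local equation of $m\partial_d$, $m\ge 1$, then
$\Theta+\frac1m\log|\varphi|$ extends continuously across the boundary.
\end{mainth}

For $\phi$ defined over a number field $L$, let $\Theta_v(\phi)$ be the value of
\eqref{eq:Theta} at a place $v$ of $L$, and set
\begin{gather*}
 h^*(\phi):=\frac{1}{[L:\bQ]}\sum_v[L_v:\bQ_v]\,\Theta_v(\phi).
\end{gather*}

\begin{maincoro}\label{th:height}
On $\rM_d(\overline{\bQ})$, the function $h^*$ is a Weil height associated with
the ample divisor $\partial_d$, and $h^*(\phi^n)=h^*(\phi)$ for every $n\ge 1$.
\end{maincoro}

The critical height also transforms exactly under iteration. Ingram
\cite{Ingram18} showed that it is comparable to an ample height, up to
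multiplicative constants and away from the flexible Latt\`es maps. In Corollary
\ref{th:height} the error is bounded and there is no exceptional locus.

Section \ref{sec:background} collects standard facts, and Section \ref{sec:key}
contains the computations on which everything else depends. Theorems
\ref{th:lattice} and \ref{th:main} are proved in Sections \ref{sec:lattice} and
\ref{sec:main}, respectively. Sections \ref{sec:inverse} and
\ref{sec:components} treat Theorem \ref{th:boundary}, and Section
\ref{sec:complex} treats Theorem \ref{th:complex} and Corollary \ref{th:height}.

\section{Background}\label{sec:background}

We write $\epsilon_0=(1,0)$ and $\epsilon_1=(0,1)$, and $\|X\|$ for the maximum
norm on $K^2$.

\subsection{Resultants}\label{sec:res}

The resultant is a form of degree $2d$ over $\bZ$ in the coefficients of $F$. It
is the determinant in degree one, and it satisfies
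$\Res(F\circ G)=(\Res F)^{\deg G}(\Res G)^{(\deg F)^2}$. Hence
\begin{gather}
 \Res(F^M)=(\det M)^w\Res F\quad\text{and}\quad
 \Res(F^n)=(\Res F)^{d^n(d^n-1)/w}.\label{eq:res}
\end{gather}
We also have $\cK_{F^M}=M^{-1}\cK_F$ and $\cK_{F^n}=\cK_F$, and any two lifts of
$\phi$ are conjugate by a scalar matrix. This shows that $\Theta$ is well defined
on conjugacy classes and satisfies \eqref{eq:inv}.

Over a non-archimedean field, we have the standard estimate (see
\cite[\S10.1]{BR10})
\begin{gather}
 \|F(X)\|\ge|\Res F|\cdot\|X\|^d\quad\text{when }\|F\|=1.\label{eq:lower}
\end{gather}
If $Z_1,\ldots,Z_d$ are vectors of norm $1$ representing the zeros of $F_i$, then
by Gauss's lemma
\begin{gather}
 |\Res F|=\|F_i\|^d\prod_{j=1}^d|F_{1-i}(Z_j)|.\label{eq:poisson}
\end{gather}
By homogeneity, we also have
\begin{gather}
 F^{-1}\bigl((K^\circ)^2\bigr)\subset(K^\circ)^2
 \ \Longleftrightarrow\ \|F(X)\|\ge\|X\|^d\text{ on }K^2
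 \ \Longrightarrow\ \cK_F\subset(K^\circ)^2.\label{eq:escape}
\end{gather}
The same holds over $\bC$ with the closed unit bidisk in place of $(K^\circ)^2$.

\subsection{The scheme of invariant pairs}\label{sec:pairs}

For each of the four maps $\pi:\{0,1\}\to\{0,1\}$, let
$Z_\pi\subset V_d^\circ\times\bA^4$ be the subscheme defined by
\begin{gather*}
 F(X_i)=X_{\pi(i)}\quad(i=0,1).
\end{gather*}
These four equations of degree $d$ have no solution at infinity in $\bP^4$, since
$F^{-1}(0)=\{0\}$. So $Z_\pi$ is finite over $V_d^\circ$. Being a relative
complete intersection, it is locally free of rank $d^4$. The invariant pairs of
$F$ are the points over $F$ of the $Z_\pi$ with $X_0\wedge X_1\ne 0$.

We will use that
\begin{gather}
 (u_0,u_1)\mapsto\bigl(u_0^d/u_{\pi(0)},\,u_1^d/u_{\pi(1)}\bigr)\label{eq:isogeny}
\end{gather}
is an isogeny of $\mathbb{G}_m^2$, because its matrix of exponents is
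non-singular for $d\ge 2$. So it is surjective with finite fibers, and over a
non-archimedean field the preimage of a pair of units consists of pairs of units.

\subsection{A valuative test for integrality}

\begin{lemma}\label{th:valuative}
Let $L$ be a finitely generated field extension of $\Frac B$, and let $S$ be a
finitely generated $B$-subalgebra of $L$. Then the integral closure of $S$ in $L$
is a finite $S$-module. It contains every $a\in L$ such that $|a|\le 1$ for all
embeddings of $L$ into a non-archimedean field $K$ that send $S$ into $K^\circ$.
\end{lemma}

\begin{proof}
The algebraic closure of $\Frac S$ in $L$ is finite over $\Frac S$, and $S$ is a
Nagata ring \cite[\S31]{Matsumura}. This gives the first assertion. If $a$ is not
integral over $S$, then $1/a$ lies in a maximal ideal of $S[1/a]$. The
localization at this ideal is dominated by a discrete valuation ring of $L$
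\cite[II, Exercise 4.11]{Hartshorne}. In the completed algebraic closure of $L$
for this valuation, we have $S\subset K^\circ$ and $|a|>1$.
\end{proof}

\subsection{Preimages of the Gauss point}\label{sec:gauss}

The following facts are needed only in Section \ref{sec:components}; see
\cite{BR10,Faber} and \cite[\S1.1]{Okuyama26}. Let $\sP^1$ be the Berkovich
projective line over $K$ and $\xi_g$ its Gauss point. The components of
$\sP^1\setminus\{\xi_g\}$ are indexed by $\bP^1(\tilde K)$, and we call them
residue classes. For $\phi\in\Rat_d(K)$, the set $\phi^{-1}(\xi_g)$ consists of
finitely many type II points, whose local degrees add up to $d$.

Let $\xi$ be the type II point of a disk $a+tK^\circ$. Reducing
$s\mapsto\phi(a+ts)$ and cancelling common factors gives a map
$\rho_\xi:\bP^1_{\tilde K}\to\bP^1_{\tilde K}$. Its degree is the local degree of
$\phi$ at $\xi$ if $\phi(\xi)=\xi_g$, and is $0$ otherwise. Its value at a
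direction at $\xi$ is the residue class containing the image of a short open
segment issuing from $\xi$ in that direction. Finally, if $F$ is a lift with
$\|F\|=1$, then $\tilde F=H\cdot G$, where $G$ is a lift of $\rho_{\xi_g}$ and
$H$ is a form. The order of $H$ at a residue class is the number of points of
$\phi^{-1}(\xi_g)$ in that class, counted with local degrees.

\section{Key computations on preimages of lattices}\label{sec:key}

Let $K$ be a non-archimedean field and let $F\in V_d^\circ(K)$.

\begin{lemma}\label{th:disk}
Let $p\in K[z]^2$ be non-constant, and let $a\in K$ satisfy $\|p(a)\|\le 1$. Then
there is $t\in K^\times$ such that $q(s):=p(a+ts)$ has coefficients in $K^\circ$
and non-constant reduction. The disk $a+tK^\circ$ is the largest disk about $a$
on which $\|p\|\le 1$, and it contains a zero of one of the two components of
$p$.
\end{lemma}

\begin{proof}
Write $p(a+z)=\sum_ic_iz^i$ with $c_i\in K^2$, and choose $t$ with
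$|t|=\min_{i\ge 1}\|c_i\|^{-1/i}$. The maximality of the disk follows from the
maximum principle. A polynomial over $K^\circ$ with non-constant reduction has a
zero in $K^\circ$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{th:preimage}
Let $\Lambda$ be a lattice with basis $Y_0,Y_1$. Then $F^{-1}(\Lambda)$ spans the
same $K^\circ$-module as its finite subset $F^{-1}(\{Y_0,Y_1\})$. This module is
a lattice $F^\#\Lambda$, and it has a basis contained in $F^{-1}(\Lambda)$.
\end{lemma}

\begin{proof}
The set $\Sigma:=F^{-1}(\{Y_0,Y_1\})$ is not contained in a line through $0$,
since $F$ maps such lines to such lines. Two elements of $\Sigma$ maximizing
$|X\wedge X'|$ therefore form a basis of the $K^\circ$-span of $\Sigma$.
Composing $F$ with linear maps on both sides, we may assume that $Y_i=\epsilon_i$
and that this span is $(K^\circ)^2$.

Suppose that $X\in F^{-1}(\Lambda)$ and $\|X\|>1$. By symmetry, we may write
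$X=c\cdot(1,a)$ with $|c|>1$. Lemma \ref{th:disk} applied to $p(z)=F(c,cz)$ gives
$z\in K$ such that $F(c,cz)=u\epsilon_i$ for some $i$ and some $u$ with
$0<|u|\le 1$. Then $u^{-1/d}(c,cz)$ belongs to $\Sigma$ but not to
$(K^\circ)^2$, a contradiction.
\end{proof}

\begin{lemma}\label{th:pair}
Suppose that $\|F(X)\|\ge\|X\|^d$ on $K^2$.
\begin{enumerate}[(i)]
\item\label{item:resbound} We have $|\Res F|\ge\|F\|^d\ge 1$.
\item\label{item:pair} If equality $\|F(X)\|=\|X\|^d$ holds at both vectors of
some basis of $(K^\circ)^2$, then some invariant pair of $F$ is a basis of
$(K^\circ)^2$, and $\cK_F$ spans $(K^\circ)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\|F\|\ge 1$. Apply \eqref{eq:poisson} with $\|F_i\|=\|F\|$. Each factor
$|F_{1-i}(Z_j)|=\|F(Z_j)\|$ is at least $1$, which proves
(\ref{item:resbound}).

For (\ref{item:pair}), we may assume that the given basis is
$\epsilon_0,\epsilon_1$. It is enough to find a basis $U_0,U_1$ of $(K^\circ)^2$
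and a map $\pi$ such that
\begin{gather}
 F(U_i)=c_iU_{\pi(i)}\quad\text{with }|c_i|=1\quad(i=0,1).\label{eq:almost}
\end{gather}
Indeed, by \eqref{eq:isogeny}, suitable unit multiples of $U_0,U_1$ then form an
invariant pair. This pair lies in $\cK_F$, and $\cK_F\subset(K^\circ)^2$ by
\eqref{eq:escape}.

Suppose first that $\|F\|=1$. Then $|\Res F|=1$, so $\phi$ reduces to a rational
function $\tilde\phi$ of degree $d$. If $\tilde\phi$ has two distinct fixed
points, we lift them to fixed points of $\phi$. Otherwise its only fixed point is
multiple. That point then has multiplier $1$, so it is not critical and has a
preimage different from itself. We lift these two points to a fixed point of
$\phi$ and a preimage of it. In both cases, representatives of norm $1$ satisfy
\eqref{eq:almost}.

Suppose next that $\|F\|>1$. By Lemma \ref{th:disk}, there are
$t_0,t_1\in K^\times$ such that
\begin{gather*}
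 q_0(s):=F(1,t_0s)\quad\text{and}\quad q_1(s):=F(t_1s,1)
\end{gather*}
have coefficients in $K^\circ$ and non-constant reductions. We have
$|t_0|,|t_1|<1$ because $\|F\|>1$. Write $q_i=(q_{i,0},q_{i,1})$, and choose
$\pi(i)\in\{0,1\}$ so that $\tilde q_{i,1-\pi(i)}$ is non-constant. Put
$U_0=(1,t_0s_0)$ and $U_1=(t_1s_1,1)$, with $s_0,s_1\in K^\circ$ to be
determined. These vectors form a basis of $(K^\circ)^2$, and $F(U_i)$ is
proportional to $U_{\pi(i)}$ if and only if
\begin{gather*}
 H_i(s_0,s_1):=q_{i,1-\pi(i)}(s_i)-t_{\pi(i)}s_{\pi(i)}\,q_{i,\pi(i)}(s_i)=0.
\end{gather*}
The reduction of $H_i$ is a non-constant polynomial in $s_i$ alone. So the
self-map $(H_0,H_1)$ of the closed unit bidisk has finite reduction. A morphism
of affinoids with finite reduction is finite \cite[Theorem 6.3.5/1]{BGR}, and a
finite self-map of the bidisk is surjective for reasons of dimension. Hence
$H_0,H_1$ have a common zero in $(K^\circ)^2$. At this zero,
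$1\le\|F(U_i)\|=\|q_i(s_i)\|\le 1$, so \eqref{eq:almost} holds.
\end{proof}

\section{Proof of Theorem \ref{th:lattice}}\label{sec:lattice}

Assume first that $K$ is spherically complete and $|K^\times|=\bR_{>0}$. Then
every ultrametric norm on $K^2$ has an orthonormal basis \cite[\S2.4.4]{BGR}, so
taking unit balls is a bijection from norms to lattices. A uniform limit of
logarithms of norms is the logarithm of a norm. Hence the set of lattices is
complete for the Goldman--Iwahori metric \cite{GI}
\begin{gather*}
 \operatorname{dist}(\Lambda,\Lambda')
 :=\inf\bigl\{\log|c|:c^{-1}\Lambda\subset\Lambda'\subset c\Lambda\bigr\}.
\end{gather*}
The self-map $F^\#$ of this set given by Lemma \ref{th:preimage} preserves
inclusions and satisfies $F^\#(c^d\Lambda)=c\,F^\#\Lambda$. It is therefore a
contraction of ratio $1/d$, and has a fixed point $\Lambda$.

Then $F^{-1}(\Lambda)\subset\Lambda$, and $\Lambda$ has a basis contained in
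$F^{-1}(\Lambda)$. Conjugate $F$ so that this basis is $\epsilon_0,\epsilon_1$.
By \eqref{eq:escape}, we have $\|F(X)\|\ge\|X\|^d$ on $K^2$, with equality at
$\epsilon_0$ and $\epsilon_1$. By Lemma \ref{th:pair}(\ref{item:pair}), $\Lambda$
has a basis that is an invariant pair.

A general $K$ embeds isometrically into an algebraically closed field $K'$ as
above \cite{Poonen93}. The invariant pair obtained over $K'$ is defined over $K$,
since the fiber of $Z_\pi$ over $F$ is finite and $K$ is algebraically closed. So
in all cases there is an invariant pair spanning a lattice $\Lambda\subset K^2$
with $F^{-1}(\Lambda)\subset\Lambda$.

Every invariant pair lies in $\cK_F$. By \eqref{eq:escape}, every lattice
containing its own preimage contains $\cK_F$. Hence $\Lambda=\Lambda_F$, and
(\ref{item:hull}) holds. Two vectors of a lattice maximize $|X\wedge Y|$ on that
lattice if and only if they form a basis, so (\ref{item:max}) follows.

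If $F$ is normalized, then (\ref{item:hull}) and Lemma
\ref{th:pair}(\ref{item:resbound}) give
\begin{gather}
 e^{w\Theta(\phi)}=|\Res F|\ge\frac{\|F\|^{2d}}{|\Res F|}.\label{eq:normalized}
\end{gather}
This is the first inequality in (\ref{item:minres}). If moreover
$\Theta(\phi)=0$, then $|\Res F|=\|F\|=1$, so $F$ has good reduction. For the
second inequality, let $F$ be any lift of any conjugate of $\phi$ with
$\|F\|=1$. By \eqref{eq:lower}, $\|X\|^{d-1}\le|\Res F|^{-1}$ on $\cK_F$, so
\begin{gather*}
 w\Theta(\phi)\le-2d\log|\Res F|+\log|\Res F|=(2d-1)\log|\Res F|^{-1}.
\end{gather*}
In particular, potential good reduction implies $\Theta(\phi)=0$. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\subsection{The invariants of pairs}

Set $N:=4d^4$. The function $\delta:=(X_0\wedge X_1)^w\Res F$ is regular on
$\bigsqcup_\pi Z_\pi$, which is finite and locally free of rank $N$ over
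$V_d^\circ$. Let
\begin{gather}
 \zeta^N+I_1\zeta^{N-1}+\cdots+I_N\in B[V_d^\circ][\zeta]\label{eq:charpoly}
\end{gather}
be the characteristic polynomial of multiplication by $\delta$. By
\eqref{eq:res}, $\delta$ is invariant under
$(F,X_0,X_1)\mapsto(F^M,M^{-1}X_0,M^{-1}X_1)$. Hence $I_1,\ldots,I_N\in A_d$.

At a geometric point $F$, the non-zero roots of \eqref{eq:charpoly} are the
values of $\delta$ on the invariant pairs of $F$. Over a non-archimedean field,
the largest absolute value of a root is $\max_j|I_j|^{1/j}$. Since $\Theta\ge 0$,
Theorem \ref{th:lattice} gives
\begin{gather}
 e^{\Theta(\phi)}=\max\bigl\{1,\ |I_j(\phi)|^{1/(wj)}\ (1\le j\le N)\bigr\}
 \label{eq:model}
\end{gather}
for every non-archimedean $K$ over $B$ and every $\phi\in\Rat_d(K)$.

\begin{lemma}\label{th:finite}
Let finitely many $b_i\in A_d$ and integers $m_i\ge 1$ satisfy
$e^{\Theta(\phi)}=\max\{1,\max_i|b_i(\phi)|^{1/m_i}\}$ for every non-archimedean
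$K$ over $B$ and every $\phi\in\Rat_d(K)$. Then $R_d$ is a finite module over its
subalgebra $S$ generated by $T$ and the $b_iT^{m_i}$.
\end{lemma}

\begin{proof}
The hypothesis shows that $S\subset R_d$. Consider an embedding of
$L:=(\Frac A_d)(T)$ into a non-archimedean field $K$ that sends $S$ into
$K^\circ$. It makes $K$ a field over $B$, and its restriction to $A_d$ is
evaluation at some $\phi\in\Rat_d(K)$. We have $|T|\le 1$ and
$|b_i(\phi)||T|^{m_i}\le 1$, so $e^{\Theta(\phi)}|T|\le 1$. Hence $|aT^m|\le 1$
for every $a\in R_{d,m}$. By Lemma \ref{th:valuative}, $R_d$ is contained in a
finite $S$-module, and $S$ is Noetherian.
\end{proof}

\subsection{Proof of (\ref{item:fg})}

By \eqref{eq:model} and Lemma \ref{th:finite}, $R_d$ is finitely generated, and
\begin{gather}
 \varpi:=[T^w:I_1T^w:I_2T^{2w}:\cdots:I_NT^{Nw}]:
 \rM^*_{d,B}\to\bP(1,1,2,\ldots,N)\label{eq:varpi}
\end{gather}
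is a finite morphism. So $\rM^*_{d,B}$ is integral and projective, and
$\partial_d$ is $\bQ$-Cartier and ample.

The ring $A_d$ is normal, being the ring of invariants of a normal domain. The
integral closure of $R_d$ in $A_d[T]$ is graded. If $aT^m$ belongs to it, then
$a^l+b_1a^{l-1}+\cdots+b_l=0$ for some $b_i\in R_{d,im}$, and the ultrametric
inequality gives $a\in R_{d,m}$. Hence $R_d$ is integrally closed in the normal
domain $A_d[T]$, so it is normal.

Finally, $D_+(T)=\Spec\bigcup_mR_{d,m}$. Every $a\in A_d$ can be written as
$H/\Res^j$, where $H$ is a form over $B$ of degree $2dj$. Evaluating at a
normalized $F$ and using \eqref{eq:normalized}, we get
\begin{gather*}
 |a(\phi)|\le\bigl(\|F\|^{2d}/|\Res F|\bigr)^j\le e^{jw\Theta(\phi)}.
\end{gather*}
So $a\in R_{d,jw}$, and $D_+(T)=\rM_{d,B}$.

\subsection{Proof of (\ref{item:iterate})}

By \eqref{eq:inv}, $\Phi_n^*:A_{d^n}\to A_d$ maps $R_{d^n,m}$ into $R_{d,m}$. It
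therefore induces a graded homomorphism $R_{d^n}\to R_d$ sending $T$ to $T$. By
\eqref{eq:inv} and by \eqref{eq:model} in degree $d^n$, the pullbacks of the
invariants $I_j$ of degree $d^n$ satisfy the hypothesis of Lemma \ref{th:finite},
with $m_j=d^n(d^n-1)j$. Hence $R_d$ is a finite $R_{d^n}$-module. A finite graded
homomorphism induces a finite morphism defined on the whole of $\Proj$. This
morphism restricts to $\Phi_n$ on $D_+(T)$, and it pulls $\operatorname{div}(T)$
back to $\operatorname{div}(T)$.

\subsection{Proof of (\ref{item:quad})}

Let $d=2$, so that $w=2$. We have $A_2=\bZ[\sigma_1,\sigma_2]$
\cite{Silverman98}. The product of the three fixed point multipliers $\lambda_i$
is $\sigma_1-2$, and the multiplier of a $2$-cycle is $2\sigma_1+\sigma_2$
\cite[\S3]{Milnor93}; these identities hold over $\bZ$. In particular,
\begin{gather*}
 \mu:=\max\{1,|\lambda_1|,|\lambda_2|,|\lambda_3|\}
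 =\max\{1,|\sigma_1|,|\sigma_2|^{1/2}\}.
\end{gather*}
By \eqref{eq:res}, the value of $\delta$ on an invariant pair is the resultant of
$F$ written in that basis. Up to exchanging the two vectors, there are three
cases:
\begin{gather*}
 \begin{array}{|c|c|c|}
 \hline
 F(x,y)&\pm\Res F&\text{multipliers}\\
 \hline
 (x^2+axy,\ y^2+bxy)&1-ab&a,b\text{ at the two fixed points}\\
 (x^2+axy+y^2,\ bxy)&b^2&b\text{ at the fixed point}\\
 (y^2+axy,\ x^2+bxy)&1-ab&ab\text{ at the $2$-cycle}\\
 \hline
 \end{array}
\end{gather*}
So $|\delta|\le\mu^2$ in every case. A fixed point with non-zero multiplier has a
second preimage, so it occurs in the second row. Together with $\Theta\ge 0$,
this gives $e^{\Theta}=\mu$. By Lemma \ref{th:finite}, $R_2$ is finite over
$\bZ[T,\sigma_1T,\sigma_2T^2]$. The latter ring is normal and has the same
fraction field, so the two rings coincide. \qed

\section{Inverse reductions and proof of Theorem
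\ref{th:boundary}(\ref{item:points})}\label{sec:inverse}

From now on $B=k$ is an algebraically closed field, and $K$ is over $k$. By
\eqref{eq:model} and \eqref{eq:varpi}, $\spe(\phi)$ lies on the boundary if and
only if $\Theta(\phi)>0$.

The map $(F,X)\mapsto(F,F(X))$ is finite and locally free of rank $d^2$. For a
linear form $\ell$, the characteristic polynomial of $\ell(X)$ is the Chow form
of the fiber,
\begin{gather*}
 \Ch_F(\zeta,Y,\ell):=\prod_{F(X)=Y}\bigl(\zeta-\ell(X)\bigr).
\end{gather*}
It is a polynomial in $(\zeta,Y,\ell)$ whose coefficients are regular functions
on $V_d^\circ$. A polynomial over $K$ has coefficients in $K^\circ$ if and only
if its values at all integral points lie in $K^\circ$. Hence
\begin{gather}
 F^{-1}\bigl((K^\circ)^2\bigr)\subset(K^\circ)^2\ \Longleftrightarrow\
 \Ch_F\text{ has coefficients in }K^\circ.\label{eq:chow}
\end{gather}
If $F$ is normalized and $Y\in(K^\circ)^2$, then the reduction of the multiset
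$F^{-1}(Y)$ is determined by $\tilde Y$ and the reduction of $\Ch_F$. This
multiset is, by definition, $\Gamma_F(\tilde Y)$. It satisfies
$\Gamma_F(c^d\tilde Y)=c\,\Gamma_F(\tilde Y)$. We identify $\Gamma_F$ with the
reduction of $\Ch_F$, and write $k(\Gamma_F)\subset\tilde K$ for the field
generated by its coefficients.

\begin{lemma}\label{th:shape}
Let $F$ be normalized with $\Theta(\phi)>0$. Then the set
\begin{gather*}
 \cD:=\bigl\{[X]\in\bP^1(K):\|F(X)\|=\|X\|^d\bigr\}
\end{gather*}
meets at least two and at most finitely many residue classes. Suppose that it
does not meet the class of $\infty$. Then the following hold.
\begin{enumerate}[(i)]
\item $\cD$ is a finite disjoint union of disks $D_j=a_j+t_jK^\circ$,
$1\le j\le r$, with $|a_j|\le 1$ and $0<|t_j|<1$. Each
$p_j(s):=F(1,a_j+t_js)$ has coefficients in $K^\circ$, and $\tilde p_j$ is a pair
of coprime polynomials of maximal degree $e_j\ge 1$.
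\item For $Y\in\tilde K^2\setminus\{0\}$, the non-zero points of $\Gamma_F(Y)$
are the points $c\cdot(1,\tilde a_j)$, where $s$ runs over the roots of
$\tilde p_j(s)\wedge Y$ and $c$ over the roots of $c^d\tilde p_j(s)=Y$, with
multiplicities.
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant pair that is a basis of $(K^\circ)^2$ gives points of $\cD$ in two
residue classes. Since $|\Res F|>1$, we have $\|F\|>1$.

For $a\in\cD\cap K^\circ$, apply Lemma \ref{th:disk} to $F(1,z)$. The resulting
$t$ satisfies $|t|<1$ because $\|F\|>1$. On $a+tK^\circ$ we have both
$\|F(1,z)\|\le 1$ and $\|F(1,z)\|\ge 1$. So this disk lies in $\cD$, and the
reduction of $F(1,a+ts)$ vanishes nowhere. By maximality, two such disks are
equal or disjoint. Each contains a zero of $F_0F_1$, so there are finitely many.
Exchanging the coordinates treats the class of $\infty$. This proves everything
except (ii).

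Let $\|Y\|=1$. A point $X\in F^{-1}(Y)$ has non-zero reduction if and only if
$[X]\in\cD$, that is, $X=c\cdot(1,a_j+t_js)$ with $s\in K^\circ$ and
$c^dp_j(s)=Y$. The polynomial $p_j\wedge Y$ has non-zero reduction, so its roots
in $K^\circ$ reduce to the roots of $\tilde p_j\wedge\tilde Y$, with
multiplicities. This gives (ii).
\end{proof}

The hypothesis on $\infty$ can always be arranged by a conjugation in
$\GL_2(K^\circ)$. So for every normalized $F$ with $\Theta(\phi)>0$, we obtain
two consequences.
\begin{enumerate}[(a)]
\item The values of $\Gamma_F$ lie on finitely many lines through $0$. For any
basis $Y_0,Y_1$ of $\tilde K^2$, each of these lines contains a non-zero point of
$\Gamma_F(Y_0)\cup\Gamma_F(Y_1)$, since one of the two polynomials
$\tilde p_j\wedge Y_i$ is non-constant.
\item There are only finitely many invariant pairs of $\Gamma_F$, that is, bases
$(X_0,X_1)$ of $\tilde K^2$ with $X_i\in\Gamma_F(X_{\pi(i)})$ for some $\pi$.
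Indeed, write $X_i=u_iU_i$, where each $U_i$ is a fixed generator of one of the
lines in (a). Then $u_i^d/u_{\pi(i)}$ lies in a finite set, and
\eqref{eq:isogeny} has finite fibers.
\end{enumerate}

Next we relate $\Gamma_F$ to $\spe(\phi)$. Let $W_\pi\subset V_d^\circ$ be
defined by $F(\epsilon_i)=\epsilon_{\pi(i)}$, $i=0,1$. It is a non-empty open
subset of an affine space. On $W_\pi$, put
\begin{gather*}
 \tau_0:=1/\Res\quad\text{and}\quad\tau_j:=I_j/\Res^j\quad(1\le j\le N).
\end{gather*}
Since $\Res F=\delta(F,\epsilon_0,\epsilon_1)$ is a root of \eqref{eq:charpoly},
we have
\begin{gather}
 1+\tau_1+\cdots+\tau_N=0.\label{eq:hyperplane}
\end{gather}
Let $C'_\pi\subset k[W_\pi]$ be the subalgebra generated by
$\tau_0,\ldots,\tau_N$, let $C''_\pi$ be the one generated by the coefficients of
$\Ch$, and let $C_\pi$ be the one generated by both. Set $U_\pi:=\Spec C_\pi$.

\begin{lemma}\label{th:chart}
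A point $F\in W_\pi(K)$ is normalized if and only if it sends $C'_\pi$ into
$K^\circ$, and also if and only if it sends $C''_\pi$ into $K^\circ$. The algebra
$C_\pi$ is finite over both $C'_\pi$ and $C''_\pi$. The morphism
\begin{gather*}
 \varpi_\pi:=[\tau_0:\tau_1:\cdots:\tau_N]:U_\pi\to\bP(1,1,2,\ldots,N)
\end{gather*}
has finite fibers.
\end{lemma}

\begin{proof}
By \eqref{eq:model}, all $|\tau_j(F)|$ are at most $1$ if and only if
$|\Res F|\ge e^{w\Theta(\phi)}$. By Theorem \ref{th:lattice}(\ref{item:max}),
this means that $F$ is normalized. The statement for $C''_\pi$ follows from
\eqref{eq:chow} and Theorem \ref{th:lattice}(\ref{item:hull}), because
$\epsilon_0,\epsilon_1\in\cK_F$. Lemma \ref{th:valuative} now gives both
finiteness statements. The hyperplane \eqref{eq:hyperplane} does not contain the
origin and meets each orbit of the weighted $\mathbb{G}_m$-action in a finite
set, which gives the last assertion.
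\end{proof}

A normalized $F\in W_\pi(K)$ thus reduces to a point $y\in U_\pi(\tilde K)$. Its
image in $\Spec C''_\pi$ is $\Gamma_F$, and $\varpi_\pi(y)=\varpi(\spe(\phi))$.
All three arrows in
\begin{gather}
 \rM^*_{d,k}\xrightarrow{\ \varpi\ }\bP(1,1,2,\ldots,N)
 \xleftarrow{\ \varpi_\pi\ }U_\pi\longrightarrow\Spec C''_\pi\label{eq:zigzag}
\end{gather}
have finite fibers. By Theorem \ref{th:lattice}, every normalized $F$ has a
conjugate $F^M\in W_\pi(K)$ for some $\pi$, with $M\in\GL_2(K^\circ)$. The
columns of $\tilde M$ form an invariant pair of $\Gamma_F$, and
$\Gamma_{F^M}=\tilde M^{-1}\circ\Gamma_F\circ\tilde M$. So when
$\Theta(\phi)>0$, (b) shows that the conjugacy class of $\Gamma_F$ determines
$\Gamma_{F^M}$ up to finitely many possibilities. Together with
\eqref{eq:zigzag}, this proves Theorem \ref{th:boundary}(\ref{item:points}).
\qed

\medskip
We record a consequence for arbitrary $\tilde K$. By (b), the entries of
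$\tilde M$ are algebraic over $k(\Gamma_F)$. Hence, by \eqref{eq:zigzag},
\begin{gather}
 k(\Gamma_F)\text{ and }k\bigl(\spe(\phi),\tilde M\bigr)
 \text{ have the same algebraic closure in }\tilde K.\label{eq:closure}
\end{gather}

\section{Proof of Theorem \ref{th:boundary}(\ref{item:components})}
\label{sec:components}

The boundary is the support of a $\bQ$-Cartier divisor on a variety of dimension
$2d-2$. So all of its components have dimension $2d-3$.

We begin with a computation. Consider a function $\phi$ of the form
\eqref{eq:family} with $0<|t|<1$ and with parameters in $K^\circ$, such that the
$\tilde a_j$ are distinct and $\tilde P_0(\tilde a_j)\ne 0$. Take the lift $F$
given by
\begin{gather}
 F(1,z)=t^{-1}P(z)\cdot\bigl(1,\phi(z)\bigr),\qquad
 P(z):=P_0(z)\prod_{j=1}^rt\,P_j\Bigl(\frac{z-a_j}{t^{1/e_j}}\Bigr).\label{eq:lift}
\end{gather}
The polynomial $P$ is monic of degree $d$. The pair
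$p_j(s):=F(1,a_j+t^{1/e_j}s)$ has coefficients in $K^\circ$, and
\begin{gather}
 \tilde p_j=c_j\cdot\bigl(\tilde P_j,\ \tilde Q_j+g(\tilde a_j)\tilde P_j\bigr),
 \quad\text{where}\quad g:=\frac{\tilde Q_0}{\tilde P_0},\quad
 c_j:=\tilde P_0(\tilde a_j)\prod_{i\ne 0,j}(\tilde a_j-\tilde a_i)^{e_i}.
 \label{eq:tails}
\end{gather}

\begin{proposition}\label{th:exist}
For every boundary type $\Ve$, the point $\spe(\phi_{\Ve})$ is the generic point
of a boundary component. Distinct types give distinct components.
\end{proposition}

\begin{proof}
Let $F$ be the lift \eqref{eq:lift} of $\phi_{\Ve}$. We identify the parameters
with their reductions. By \eqref{eq:tails}, $\|F(1,z)\|=1$ on
$D_j:=a_j+t^{1/e_j}K^\circ$. On the rest of the residue class of $a_j$, we have
$|F_0(1,z)|=|t|^{-1}|z-a_j|^{e_j}>1$. The reduction of $tF$ is
$\prod_j(y-a_jx)^{e_j}$ times a lift of $g$, so $\|F(X)\|=|t|^{-1}\|X\|^d$ on all
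other residue classes. Since $r\ge 2$, Lemma \ref{th:pair} shows that $F$ is
normalized and that $\Theta(\phi_{\Ve})>0$. The $D_j$ are the disks of Lemma
\ref{th:shape}, and their degrees are the given $e_j$.

We claim that $\Gamma_F$ determines the parameters up to finitely many
possibilities. By Lemma \ref{th:shape}(ii), it determines the $a_j$ up to order,
together with the curves
\begin{gather*}
 \tilde p_j(\tilde K)=\{Y:(1,a_j)\in\Gamma_F(Y)\}.
\end{gather*}
By \eqref{eq:tails}, the point at infinity of the $j$th curve has slope $g(a_j)$.
A rational function of degree $e_0$ is determined by its values at $r\ge 2e_0+1$
points. So $P_0$, $Q_0$, and the $c_j$ are determined, and hence so is the image
of $s\mapsto(P_j(s),Q_j(s))$. This parametrization is birational onto its image,
because the degrees $e_j$ and $e_j-1$ are coprime. It is therefore unique up to
an affine change of $s$, and only finitely many such changes keep $P_j$ monic
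with $P_j(0)=0$. This proves the claim.

Hence $\trdeg_kk(\Gamma_F)=2d+1$, and \eqref{eq:closure} gives
$\trdeg_kk(\spe(\phi_{\Ve}))\ge 2d-3$. So $\spe(\phi_{\Ve})$ is the generic point
of a boundary component $\Delta$.

The local ring of $\rM^*_{d,k}$ along $\Delta$ is a discrete valuation ring. The
point $\phi_{\Ve}$ gives a local homomorphism from it to $K^\circ$, which is
injective because $\phi_{\Ve}$ lies in $\rM_{d,k}$. Thus $\phi_{\Ve}$ induces the
valuation $\operatorname{ord}_\Delta$ on $\Frac A_d$, up to scale. If two types
give the same $\Delta$, then after rescaling the absolute values, the two
functions become conjugate over a common non-archimedean extension of
$\Frac A_d$. The multiset of degrees in Lemma \ref{th:shape} is a conjugacy
invariant, so the two types are equal.
\end{proof}

\begin{proposition}\label{th:exhaust}
The generic point of every boundary component is $\spe(\phi_{\Ve})$ for some
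boundary type $\Ve$.
\end{proposition}

\begin{proof}
Let $\Delta$ be a component, and let $K_1$ be the completed algebraic closure of
$\Frac A_d$ for $\operatorname{ord}_\Delta$. Represent the tautological point of
$\rM_d(K_1)$ by a normalized element of some $W_\pi(K_1)$. Pass to an extension
$K$ of $K_1$, and conjugate by a matrix in $\GL_2(K^\circ)$ whose four reduced
entries are algebraically independent over $\tilde K_1$. Call the result $F$, and
its rational function $\phi$. By \eqref{eq:closure},
\begin{gather}
 \trdeg_kk(\Gamma_F)=(2d-3)+4=2d+1.\label{eq:full}
\end{gather}

\emph{Step 1: the shape of the tree.} We use the usual parameter count for genus
zero stable maps. Consider the convex hull of $\{\xi_g\}\cup\phi^{-1}(\xi_g)$ in
$\sP^1$, rooted at $\xi_g$. Its vertices are the root, the points of
$\phi^{-1}(\xi_g)$, and the branch points. Let $m$ be the number of vertices
other than the root. For a vertex $\xi$, let $n_\xi$ be its number of children
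and put $e_\xi:=\deg\rho_\xi$. Then $\sum_\xi e_\xi=d$ and $\sum_\xi n_\xi=m$.

Each open edge is mapped by $\phi$ into a single residue class. These image
classes, and the classes containing edges, were $\tilde K_1$-rational before the
conjugation. So none of them is now $0$ or $\infty$. In particular, each vertex
$\xi\ne\xi_g$ is the point of a disk in $K^\circ$, and
\begin{gather*}
 \rho_\xi(s)=b_\xi\prod_{i=1}^{e_\xi}\frac{s-\alpha_i}{s-\beta_i},
\end{gather*}
where $b_\xi\in\tilde K^\times$ is the value of the parent's map at the direction
of $\xi$. We choose the coordinate $s$ on this disk as follows. If $e_\xi>0$, we
arrange $\alpha_1=1$ and $\beta_1=0$. If $e_\xi=0$, then $n_\xi\ge 2$, and we put
two children in the directions $0$ and $1$. Given the data at the parent,
$\rho_\xi$ and the directions of the children of $\xi$ then depend on
$2e_\xi+n_\xi-2$ parameters. At the root they depend on $2e_\xi+1+n_\xi$
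parameters. The total is $2d+1-m$.

Each disk $D_j$ of Lemma \ref{th:shape} gives a vertex $\xi_j\ne\xi_g$ with
$e_{\xi_j}=e_j$. This vertex is a leaf: since $\tilde p_j$ vanishes nowhere, each
maximal open subdisk of $D_j$ is mapped into one residue class. The point
$\tilde a_j$ is the direction of a child of the root, and $\tilde p_j$ is
determined by $\rho_{\xi_j}$ and one scalar. By Lemma \ref{th:shape}(ii), the
pairs $(\tilde a_j,\tilde p_j)$ determine $\Gamma_F$. So \eqref{eq:full} gives
\begin{gather*}
 2d+1\le(2d+1-m)+r.
\end{gather*}
Since $r\le m$, we have $r=m$, and all the parameters counted are algebraically
independent. Thus the only vertices other than the root are the leaves $\xi_j$,
and the $\tilde a_j$ are distinct. Moreover, $g:=\rho_{\xi_g}$ is a generic map
of degree $e_0=d-\sum_{j\ge 1}e_j$, so $g(\infty)\ne\infty$.

Each pair $(\tilde a_j,\tilde p_j)$ depends on only $2e_j+1$ parameters, namely
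$\tilde a_j$, $b_{\xi_j}$, the scalar, and the $2e_j-2$ free zeros and poles.
Using \eqref{eq:full} again, we get $2d+1\le 2(d-e_0)+r$, that is,
$r\ge 2e_0+1$. Also $r\ge 2$ by Lemma \ref{th:shape}. So
$\Ve=\{e_1,\ldots,e_r\}$ is a boundary type.

\emph{Step 2: partial fractions.} We have $g(\infty)\ne\infty$ and
$g(\tilde a_j)\ne\infty$. By Subsection \ref{sec:gauss}, it follows that
$F_0(1,z)=t^{-1}P(z)$, where $|t|^{-1}=\|F\|>1$ and $P\in K^\circ[z]$ is monic of
degree $d$ with exactly $e_j$ roots in the class $\tilde a_j$. All of these $e_j$
roots lie in $D_j$, since $\rho_{\xi_j}$ has $e_j$ finite poles. We now take
$a_j$ to be one of them. The supremum of $|F_0(1,z)|$ on $D_j$ is $1$, so
$|t_j|^{e_j}=|t|$. We may thus take $t_j=t^{1/e_j}$, a power of a fixed root
$t^{1/d!}$.

Then $P$ factors as in \eqref{eq:lift}, with monic $P_j\in K^\circ[s]$ and with
$P_j(0)=0$ for $j\ge 1$. The corresponding partial fraction expansion of $\phi$
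has the form \eqref{eq:family}. For $j\ge 1$, the function
$P_j(s)\phi(a_j+t_js)$ belongs to $K^\circ\langle s\rangle$, and $Q_j$ is its
remainder under Weierstrass division by $P_j$. So $Q_j\in K^\circ[s]$. Then
$\phi$ and all the terms with $j\ge 1$ have Gauss norm at most $1$, so
$Q_0\in K^\circ[z]$ as well.

By \eqref{eq:tails}, the reductions of the $2d+1$ parameters of this expansion
determine $\Gamma_F$. By \eqref{eq:full}, these reductions are algebraically
independent over $k$. Hence the parameters generate a trivially valued, purely
transcendental extension of $k$, and the absolute value on the field obtained by
adjoining $t^{1/d!}$ is $t$-adic. So $\phi$ is a base change of $\phi_{\Ve}$, and
$\spe(\phi_{\Ve})$ is the generic point of $\Delta$.
\end{proof}

Propositions \ref{th:exist} and \ref{th:exhaust} together prove Theorem
\ref{th:boundary}(\ref{item:components}).

\section{Proofs of Theorem \ref{th:complex} and Corollary \ref{th:height}}
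\label{sec:complex}

\subsection{Proof of Theorem \ref{th:complex}}

Let $k=\bC$. For a non-empty compact set $E\subset\bC^2$, put
$\alpha(E):=\max_{X,Y\in E}|X\wedge Y|$. Let $\bB$ be the closed unit bidisk, and
let $\bE$ be its intersection with the union of the two coordinate axes.

\emph{The interior.} Locally on $V_d^\circ(\bC)$, there is $c>1$ with
$c^{-1}\bB\subset\cK_F\subset c\bB$. Applying $F^{-n}$ shows that
$\log\alpha(F^{-n}(\bB))$ converges locally uniformly to $\log\alpha(\cK_F)$. The
function $F\mapsto\log\alpha(F^{-n}(\bB))$ is continuous. It is the supremum over
$Y,Y'\in\bB$ of
\begin{gather*}
 \log\max\bigl\{|X\wedge X'|:F^n(X)=Y,\ F^n(X')=Y'\bigr\}.
\end{gather*}
This is the logarithm of the largest modulus of a root of a monic polynomial with
coefficients holomorphic in $F$, so it is plurisubharmonic or identically
$-\infty$. Hence $\Theta$ is continuous and plurisubharmonic on
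$V_d^\circ(\bC)$, and so on the quotient $\rM_d(\bC)$.

It remains to show that
\begin{gather}
 \psi:=\Theta-\frac1w\log\max\bigl\{1,\ |I_j|^{1/j}\ (1\le j\le N)\bigr\}
 \label{eq:psi}
\end{gather}
extends continuously to $\rM^*_{d,\bC}(\bC)$. Indeed, by \eqref{eq:varpi}, the
subtracted term is a continuous Green function for $\partial_d$.

\emph{Limits on the charts.} On $W_\pi(\bC)$ we have
\begin{gather*}
 \psi(F)=\log\alpha(\cK_F)
 -\frac1w\log\max\bigl\{|\tau_0|,\ |\tau_j|^{1/j}\ (1\le j\le N)\bigr\}.
\end{gather*}
The last term is continuous on $U_\pi(\bC)$ by \eqref{eq:hyperplane}. Fix
$y\in U_\pi(\bC)$ with $\tau_0(y)=0$. We claim that $\log\alpha(\cK_F)$ has a
finite limit as the image of $F\in W_\pi(\bC)$ in $U_\pi(\bC)$ tends to $y$.

The morphism $W_\pi\to U_\pi$ is dominant. So by curve selection and Lemma
\ref{th:chart}, every $y'\in U_\pi(\bC)$ is the reduction of a normalized point
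of $W_\pi$ over the completed field of Puiseux series. Hence the Chow form at
$y'$ defines a $d^2$-valued self-map $\Gamma_{y'}$ of $\bC^2$. The multiset
$\Gamma_{y'}(Y)$ depends continuously on $(y',Y)$, and $\Gamma_{y'}=F^{-1}$ when
$y'$ is the image of $F\in W_\pi(\bC)$.

Since $\Gamma_{y'}(R\bB)=R^{1/d}\Gamma_{y'}(\bB)$, there is $R\ge 1$ such that
$\Gamma_{y'}(R\bB)\subset R\bB$ for all $y'$ near $y$. If such a $y'$ is the
image of $F$, then $\cK_F\subset R\bB$ by \eqref{eq:escape}. Also
$\bE\subset\cK_F$, because $\epsilon_0,\epsilon_1\in\cK_F$. Hence
$\Gamma_{y'}^n(\bE)\subset\cK_F\subset\Gamma_{y'}^n(R\bB)$ for every $n$. Letting
$y'\to y$, we obtain
\begin{gather}
 1\le\alpha\bigl(\Gamma_y^n(\bE)\bigr)\le\liminf\alpha(\cK_F)
 \le\limsup\alpha(\cK_F)\le\alpha\bigl(\Gamma_y^n(R\bB)\bigr).\label{eq:squeeze}
\end{gather}
As $\tau_0(y)=0$, property (a) of Section \ref{sec:inverse} applies to
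$\Gamma_y$. So $\Gamma_y(R\bB)$ is a bounded subset of finitely many lines, and
$\Gamma_y(\bE)$ contains a disk about $0$ in each of them. Thus
$\Gamma_y(R\bB)\subset c\,\Gamma_y(\bE)$ for some $c\ge 1$, and by homogeneity
\begin{gather*}
 \Gamma_y^n(R\bB)\subset c^{1/d^{n-1}}\,\Gamma_y^n(\bE).
\end{gather*}
The ratio of the upper limit to the lower limit in \eqref{eq:squeeze} is
therefore at most $c^{2/d^{n-1}}$ for every $n$. This proves the claim.

\emph{Limits on $\rM_d^*$.} Let a sequence $[\phi_i]\in\rM_d(\bC)$ tend to a
boundary point $x$. Then $\max_j|I_j(\phi_i)|\to\infty$, so the largest modulus
of a root of \eqref{eq:charpoly} tends to $\infty$. Take an invariant pair
realizing this root as basis. After passing to a subsequence, we get
representatives $F_{(i)}\in W_\pi(\bC)$, for a single $\pi$, with
$\tau_0(F_{(i)})\to 0$ and $|\tau_j(F_{(i)})|\le\binom Nj$ for $j\ge 1$. The
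morphism $U_\pi\to\Spec C'_\pi$ is finite, hence proper. So a further subsequence
converges in $U_\pi(\bC)$ to a point $y$ with $\tau_0(y)=0$ and
$\varpi_\pi(y)=\varpi(x)$.

By Lemma \ref{th:chart}, there are only finitely many such pairs $(\pi,y)$. By
the claim, the cluster set of $\psi$ at $x$ in $[-\infty,\infty]$ is therefore a
finite subset of $\bR$. Since $\rM^*_{d,\bC}$ is normal, $x$ has a basis of
neighborhoods whose intersections with $\rM_d(\bC)$ are connected. So the cluster
set is connected, and hence is a single point. Thus $\psi$ has a finite limit at
every boundary point, and extends continuously. \qed

\subsection{Proof of Corollary \ref{th:height}}

The invariance follows from \eqref{eq:inv}. By \eqref{eq:varpi}, the sections
$T^{wN!}$ and $I_j^{N!/j}T^{wN!}$ generate $\mathcal{O}(wN!\,\partial_d)$. So
\begin{gather*}
 \phi\mapsto\frac{1}{[L:\bQ]}\sum_v[L_v:\bQ_v]\,
 \frac1w\log\max\bigl\{1,\ |I_j(\phi)|_v^{1/j}\ (1\le j\le N)\bigr\}
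\end{gather*}
is a Weil height associated with $\partial_d$. By \eqref{eq:model} with $B=\bZ$,
its term at each finite place equals the corresponding term of $h^*$. At each
infinite place, the two terms differ by a value of the function $\psi$ in
\eqref{eq:psi}, which is bounded because $\rM^*_{d,\bC}(\bC)$ is compact. Hence
the two heights differ by at most $\sup|\psi|$. \qed

\end{document}
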